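\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\e{\epsilon}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\SVC}{\mathrm{SVC}}

\title[Sharp bounds for weak regular partitions]{Sharp bounds for weak regular partitions in $k$-uniform hypergraphs}
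\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sheats and Terry showed that weak regular partitions in a hereditary property of $k$-uniform hypergraphs grow at a constant, polynomial, exponential, or tower rate. We determine the slowest rate in each of the three unbounded ranges and the fastest rate in the tower range, and we bound the exponential range using an exponent which depends only on $k$. In particular, the tower height in Chung's regularity lemma has order $\e^{-k-5/2}/\log(1/\e)$. For $k=2$, this shows that the tower height in Szemer\'edi's regularity lemma, with the original notion of an $\e$-regular pair, has order $\e^{-9/2}/\log(1/\e)$.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to find the exponents in the classification of hereditary properties of $k$-uniform hypergraphs, or \emph{$k$-graphs}, by the size of their weak regular partitions.

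Szemer\'edi \cite{Sz} for $k=2$, and Chung \cite{Chung} in general, proved that every $k$-graph has an $\e$-regular partition of bounded size (the definitions are in Section \ref{sec:prelim}). The energy increment argument gives the bound\footnote{Here $Tw(1)=1$, $Tw(n+1)=2^{Tw(n)}$, and $Tw(x)=Tw(\lceil x\rceil)$ for real $x>0$.} $Tw(O(\e^{-k-3}))$. The following function records how much better one can do within a \emph{hereditary property}, meaning a class of finite $k$-graphs which is closed under isomorphism and induced sub-$k$-graphs and has arbitrarily large members.

\begin{definition}
For a hereditary $k$-graph property $\calH$, let $M_{\calH}(\e)$ be the least $M$ such that every sufficiently large member of $\calH$ has an $\e$-regular partition with at most $M$ parts.
\end{definition}

Extending the case $k=3$, due to Terry \cite{T} and Gishboliner, Shapira, and Wigderson \cite{GSW}, Sheats and Terry proved the following.

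\begin{theorem}[Sheats--Terry \cite{ST}]\label{thm:ST}
Let $k\geq 3$ and let $\calH$ be a hereditary $k$-graph property. As $\e\to0$, the function $M_{\calH}(\e)$ is either \textup{(1)} $Tw(\e^{-\Theta(1)})$, \textup{(2)} $2^{\e^{-\Theta(1)}}$, \textup{(3)} $\e^{-\Theta(1)}$, or \textup{(4)} eventually constant.
\end{theorem}

The proofs in \cite{ST} place the height in (1) between $\Omega(\e^{-1})$ and $O(\e^{-k-3})$. They give the exponent $2^{-k}$ in the lower bounds of (2) and (3), and the upper exponent in (2), which comes from \cite{GSW}, depends on $\calH$. The problem of refining such exponents is raised in \cite{T}. Our main theorem improves all five of these bounds, and four of the new bounds are optimal.

\begin{theorem}[Quantitative classification]\label{thm:main}
For each $k\geq 3$ there are $c,C>0$ such that, for every hereditary $k$-graph property $\calH$, there is $C_{\calH}>0$ for which one of the following holds for all sufficiently small $\e>0$.
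\begin{enumerate}
\item (tower) $\quad Tw(c\e^{-4})\leq M_{\calH}(\e)\leq Tw\big(C\e^{-k-5/2}/\log(1/\e)\big)$.
\item (exponential) $\quad 2^{c\e^{-1/(k-2)}}\leq M_{\calH}(\e)\leq 2^{C_{\calH}\,\e^{-(k^2-4)}\log^{k-1}(1/\e)}$.
\item (polynomial) $\quad c\e^{-1/(k-1)}\leq M_{\calH}(\e)\leq \e^{-C_{\calH}}$.
\item (constant) $\quad M_{\calH}(\e)=C_{\calH}$.
\end{enumerate}
Up to the values of $c$ and $C$, each of the three lower bounds, as well as the upper bound in \textup{(1)}, is attained by some property. The upper exponent in \textup{(3)} cannot be made independent of $\calH$. The exponent $k^2-4$ in \textup{(2)} cannot be replaced by any number less than
$$
\lambda_k:=\frac{(k-2)(k^2+4k+1)}{2k}>\frac{k^2-4}{2}.
$$
\end{theorem}

Thus the best upper exponent in (2) is determined only up to a factor of two, and we leave its exact value open.

The upper bound in (1) is attained by the class $\calG^{(k)}$ of all finite $k$-graphs. This part of the result is new for graphs as well.

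\begin{theorem}[Tower height]\label{thm:height}
For every $k\geq 2$,
$$
M_{\calG^{(k)}}(\e)=Tw\left(\Theta\left(\frac{\e^{-k-5/2}}{\log(1/\e)}\right)\right).
$$
The upper bound is achieved by equipartitions with at least $1/\e$ parts.
\end{theorem}

Gowers \cite{Gowers} proved that the height for graphs is $\Omega(\e^{-1/16})$ and asked for its correct order. Conlon and Fox \cite{CF} obtained $\Omega(\e^{-1})$, and Moshkovitz and Shapira \cite{MS} gave a short proof of a polynomial height. Fox and Lov\'asz \cite{FL} showed that the height is $\Theta(\e^{-2})$ for a variant of the lemma which measures the total irregularity of a partition. For the original definition, to our knowledge, the best previous bounds were their $\Omega(\e^{-2})$ and Szemer\'edi's $O(\e^{-5})$.\footnote{The height $O(\e^{-4})$ is quoted in \cite{T} for $k=2,3$. Theorem \ref{thm:height} shows that this is too small for the present definition. The bound stated in \cite{ST} is $O(\e^{-k-3})$.} Theorem \ref{thm:height} shows that the answer is $\Theta(\e^{-9/2}/\log(1/\e))$. The usual conventions about equal part sizes, diagonal pairs, and an exceptional class change $\e$ by only a constant factor, so they do not affect this order.

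The upper bound in Theorem \ref{thm:height} starts, as in \cite{Tao}, from a chain of Frieze--Kannan partitions \cite{FK}. Instead of selecting one partition in the chain, we draw parts from about $\e^{-1/2}/\log(1/\e)$ different levels. In most $k$-tuples one part is then so much finer than the others that it behaves like a single vertex. The logarithm is saved by spreading each part over an interval of levels of random length. The lower bound uses the nested partitions of Gowers \cite{Gowers}, the sparse random activation of Conlon and Fox \cite{CF}, and the random walk of densities of Fox and Lov\'asz \cite{FL}. Its main new ingredient is a lemma which lets us analyze the random construction as if the partition had been chosen first. We pass to hereditary properties using the structural results of \cite{ST}.

\section{Preliminaries}\label{sec:prelim}

This section sets up notation for regularity and collects what we need from \cite{ST}.

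\subsection{Basic notation}
Throughout, $k\geq2$ is fixed, $\e$ is sufficiently small, and logarithms have base $2$. Implied constants depend only on $k$ unless stated otherwise. Finite sets carry the uniform probability measure, written $\mu$, and integrals and $L^p$ norms refer to it unless another measure is named. We identify a $k$-graph on $V$ with its symmetric indicator function $f:V^k\to\{0,1\}$, which vanishes on tuples with a repeated entry.

A \emph{box} is a product $X=X_1\times\cdots\times X_k$, and the $X_j$ are its \emph{sides}. The \emph{cut norm} $\|g\|_\square$ is the maximum of $|\int g1_X|$ over boxes $X$. By multilinearity, it also bounds the integral of $g$ against a product of $[0,1]$-valued functions of one variable each. We use the inequalities of Chernoff, Hoeffding, McDiarmid, and Doob in their standard forms.

\subsection{Weak regularity}
An \emph{$\alpha$-subbox} of $X$ is a box with sides $B_j\subseteq X_j$ satisfying $|B_j|\geq\alpha|X_j|$. Write $d_f(B)$ for the average of $f$ on $B$. The box $X$ is \emph{$\e$-regular} if $|d_f(B)-d_f(X)|\leq\e$ for all its $\e$-subboxes $B$. A partition $\calP$ of $V$ is \emph{$\e$-regular} if the boxes in $\calP^k$ which are not $\e$-regular have total measure at most $\e$. We will often use the seminorm
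$$
\osc_\alpha(f;X)=\max\{|d_f(B)-d_f(B')|: B,B'\text{ are $\alpha$-subboxes of }X\}.
$$
A box is $\e$-regular if $\osc_\e\leq\e$, and is not $\e$-regular if $\osc_\e>2\e$.

Given sequences $\xx_j\in X_j^N$, let $f[\xx]$ be the function $(i_1,\ldots,i_k)\mapsto f(x_{1,i_1},\ldots,x_{k,i_k})$ on $[N]^k$. The next lemma is a version of the sampling theorems of \cite{GGR,AFKK}. We prove it in the appendix.

\begin{lemma}\label{lem:sampling}
Let $\theta$ be sufficiently small, let $N=\lceil\theta^{-5(k+2)}\rceil$, and let $f:X\to[0,1]$, where each side of $X$ has size at least $2kN^2/\theta$. If the $\xx_j\in X_j^N$ are independent and uniform, then with probability at least $1-\theta$,
$$
\osc_{2\theta}(f[\xx];[N]^k)\leq\osc_\theta(f;X)+\theta.
$$
\end{lemma}

\subsection{Hereditary properties and blowups}
The \emph{slice} of a $k$-graph $H$ at a $(k-2)$-set $S$ is the graph whose edges are the pairs $xy$ with $S\cup\{x,y\}\in E(H)$. Let $\SVC(H)$ be the largest VC-dimension of the neighborhood system of a slice. A property $\calH$ is \emph{close to} $\calH'$ if each $n$-vertex member of $\calH$ differs from a member of $\calH'$ in $o(n^k)$ edges.

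A \emph{blowup} of a $k$-graph $F$ replaces its vertices by disjoint sets, so that a $k$-set meeting $k$ of these sets is an edge exactly when the corresponding $k$-set is an edge of $F$. Other $k$-sets are unrestricted. Let ${\bf B}_{\calH}$ consist of those $F$ which have blowups in $\calH$ with all sets arbitrarily large. By heredity, the sizes of the sets can then be prescribed.

For a graph $G$, the class $n\otimes_kG$ consists of the $k$-graphs on $V(G)\sqcup C_1\sqcup\cdots\sqcup C_{k-2}$, where $|C_j|=n$, in which $xyc_1\ldots c_{k-2}$ (for $x,y\in V(G)$ and $c_j\in C_j$) is an edge exactly when $xy\in E(G)$.

\begin{definition}
We say $\calH$ \emph{realizes} $\calC\subseteq\{0,1\}^m$ if some $F\in{\bf B}_{\calH}$ has vertices $x_v$, for $v\in\calC$, and distinct $(k-1)$-sets $e_1,\ldots,e_m$ avoiding these vertices, such that $e_i\cup\{x_v\}\in E(F)$ exactly when $v_i=1$.
\end{definition}

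The four statements below are taken from \cite{ST}: see, respectively, Fact 2.13; Proposition 3.16 and Corollary 4.4; Corollary 4.4 and Propositions 3.10 and 6.1; and Proposition 7.2 and Lemma 7.4. Ranges refer to Theorem \ref{thm:ST}.

\begin{fact}\label{fact:ST}
Let $k\geq3$ and let $\calH$ be a hereditary $k$-graph property.
\begin{enumerate}[(i)]
\item If $\calH$ is close to a hereditary property $\calH'$, then $M_{\calH}(2\e)\leq M_{\calH'}(\e)$.
\item In range \textup{(1)}, $\calH$ meets $n\otimes_kG$ for all $n$ and all bipartite $G$, or for all $n$ and all cobipartite $G$, or for all $n$ and all split $G$.
\item In range \textup{(2)}, $\calH$ is close to a hereditary property on which $\SVC$ is bounded, and $\calH$ realizes $\{0,1\}^m$ for every $m$.
\item In range \textup{(3)}, for every $m$, $\calH$ realizes some $m$-element subset of $\{0,1\}^m$.
\end{enumerate}
\end{fact}

\section{Upper bounds in the tower range}

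This section contains the upper bound in Theorem \ref{thm:height}, along with a better bound for bipartite graphs.

\subsection{A chain of partitions}
Fix a $k$-graph $f$ on $V$. For a partition $\calQ$ of $V$, let $E^j_{\calQ}$ be the operator which averages the $j$th variable over its part, and set $f_{\calQ}=E^1_{\calQ}\cdots E^k_{\calQ}f$. We begin with a variant of the Frieze--Kannan lemma.

\begin{lemma}\label{lem:FK}
For $0<\xi<1$, every partition $\calP$ has a refinement $\calQ$ with $|\calQ|\leq|\calP|2^{2k/\xi^2}$ such that, for all $j\in[k]$,
$$
\|f-f_{\calQ}\|_\square\leq\xi\qquad\text{and}\qquad\sum_{Y\in\calQ}\|(f-E^j_{\calQ}f)1_{\{x_j\in Y\}}\|_\square\leq\xi.
$$
\end{lemma}
\begin{proof}
By symmetry we may take $j=k$. Start with $\calQ=\calP$. Both $\|f_{\calQ}\|_2^2$ and $\|E^k_{\calQ}f\|_2^2$ lie in $[0,1]$ and do not decrease under refinement. If the first inequality fails, refine by the sides of a witnessing box. This raises $\|f_{\calQ}\|_2^2$ by more than $\xi^2$.

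If the second fails, choose a witnessing box $B_Y\subseteq V^{k-1}\times Y$ for each $Y$, and obtain $\calQ'$ by splitting $Y$ along the last side of $B_Y$. For suitable signs, the function $\sum_Y\pm1_{B_Y}$ has inner product more than $\xi$ with $f-E^k_{\calQ}f$. It is bounded by $1$ and fixed by $E^k_{\calQ'}$, so $\|E^k_{\calQ'}f-E^k_{\calQ}f\|_2^2>\xi^2$. Hence there are at most $2/\xi^2$ steps.
\end{proof}

Set $\xi=\e^{k+3}$. Starting from a partition $\calP_0$ with at most two parts, obtain $\calP_{b+1}$ from $\calP_b$ by applying Lemma \ref{lem:FK} with parameter $\xi/|\calP_b|^k$. Then $|\calP_b|\leq Tw(O(b+\log(1/\e)))$. Let $z^b$ denote the part of $\calP_b$ containing $z$, and put
$$
f_b=f_{\calP_b},\qquad F_{j,b}=E^j_{\calP_b}f_{b+1}.
$$
For each $j$, the sequence $f_0,F_{j,0},f_1,F_{j,1},f_2,\ldots$ is a martingale.

Let $\bb=(b_1,\ldots,b_k)$ be a vector of positive integers with maximum $b$. Call $\bb$ \emph{tied} if the maximum is attained at least twice, and in that case set $f^{\bb}=f_{b+1}$. If it is attained only at $j$, set $f^{\bb}=F_{j,b}$. We claim that
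\begin{equation}\label{eq:chain}
\sum_{X\in\calP_{b_1}\times\cdots\times\calP_{b_k}}\|(f-f^{\bb})1_X\|_\square\leq2\xi.
\end{equation}
In the tied case there are at most $|\calP_b|^k$ terms, each at most $\xi/|\calP_b|^k$. Otherwise, write $f-f^{\bb}=E^j_{\calP_b}(f-f_{b+1})+(f-E^j_{\calP_b}f)$. The first summand contributes at most $\xi$ for the same reason, since averaging does not increase the cut norm. The second contributes at most $\xi$ by the second inequality of Lemma \ref{lem:FK}, since there are at most $|\calP_{b-1}|^{k-1}$ choices for the sides other than $X_j$.

\begin{proposition}\label{prop:bip}
Every bipartite graph $(V_1\cup V_2,E)$ has partitions $\calA_1$ of $V_1$ and $\calA_2$ of $V_2$, of size $Tw(O(\e^{-4}))$, such that the boxes in $\calA_1\times\calA_2$ which are not $\e$-regular cover at most $\e|V_1\cup V_2|^2$ pairs.
\end{proposition}
\begin{proof}
Take $k=2$ and $\calP_0=\{V_1,V_2\}$. Choose $1\leq a=O(\e^{-4})$ with $\|f_{a+2}-f_a\|_2^2\leq\e^4/32$, and use $\calP_a$ on $V_1$ and $\calP_{a+1}$ on $V_2$. Set $h=F_{2,a+1}-f_a$, so $\|h\|_2^2\leq\e^4/32$. On each box $X\in\calA_1\times\calA_2$, the function $f_a$ is constant and $h$ depends only on the first variable. Hence
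$$
\osc_\e(f;X)\leq2\big(d_{h^2}(X)/\e\big)^{1/2}+2\e^{-2}\|(f-F_{2,a+1})1_X\|_\square/\mu(X).
$$
By Markov's inequality and \eqref{eq:chain}, the two terms exceed $\e/2$ on boxes of total measure at most $\e/2$ and $8\e^2$, respectively.
\end{proof}

\subsection{Parts spread over many levels}
The next lemma says that a function cannot correlate well with rectangles of many different shapes.

\begin{lemma}\label{lem:bessel}
Let $g$ be a real function on a product of two finite sets, and let $\alpha>0$. For $u,v\in\{1,2,4,\ldots\}$ define
$$
\kappa_{u,v}(g)=\sup\frac{|\int g(x,y)\psi(x)\psi'(y)|}{(uv\alpha^2\int\psi\int\psi')^{1/4}},
$$
over nonzero $[0,1]$-valued $\psi,\psi'$ with $\int\psi\leq u\alpha$ and $\int\psi'\leq v\alpha$. Then $\sum_{u,v}\kappa_{u,v}(g)^2=O(\|g\|_2^2)$, with an absolute implied constant.
\end{lemma}
\begin{proof}
Suppose $\int\psi\leq u\alpha$ and $\int\tilde\psi\leq\tilde u\alpha$, where $u\leq\tilde u$, and let $m$ be the smaller integral. Then
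$$
\frac{\int\psi\tilde\psi}{(u\alpha\int\psi)^{1/4}(\tilde u\alpha\int\tilde\psi)^{1/4}}\leq\frac{m^{1/2}}{(u\tilde u\alpha^2)^{1/4}}\leq\Big(\frac{u}{\tilde u}\Big)^{1/4}.
$$
Choose one pair $\psi,\psi'$ for each $(u,v)$, and normalize $\psi(x)\psi'(y)$ as in the statement. The Gram matrix of these functions has nonnegative entries at most $2^{-(|\log(u/\tilde u)|+|\log(v/\tilde v)|)/4}$. Its row sums are bounded, hence so is its operator norm, and this gives the required Bessel inequality.
\end{proof}

\begin{theorem}\label{thm:towerUB}
Every sufficiently large $k$-graph has an $\e$-regular equipartition with at least $1/\e$ and at most $Tw(O(\e^{-k-5/2}/\log(1/\e)))$ parts.
\end{theorem}
\begin{proof}
Let $L=\Theta(\e^{-1/2}/\log(1/\e))$ be a power of $2$ and let $\ell=1+\log L$, so that $(L\ell)^{-2}=O(\e)$. Set $\alpha=\e/2$ and $\eta=c\e^{k+2}$, with $c$ a small constant. Some $a=O(L/\eta)$ satisfies $\|f_{a+L+1}-f_a\|_2^2\leq\eta$. Shift the indices so that $a=0$. Then $|\calP_L|\leq Tw(O(L/\eta))$, a tower of the required height.

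A \emph{comb} is a pair $(z,I)$, where $z\in V$ and $I$ is a dyadic subinterval of $[L]$. Its measure $\nu$ is the average, over $b\in I$, of the uniform measures on the sets $z^b$. We identify combs with the same $z^L$ and $I$, so there are at most $M=2L|\calP_L|$ of them. To choose a random comb, take $z$ uniformly, take a length uniformly from $\{1,2,4,\ldots,L\}$, and take $I$ uniformly among the dyadic intervals of that length. Then $\EE\nu=\mu$, and for each $b\in[L]$ and each length $u$,
\begin{equation}\label{eq:comb}
\PP(|I|=u\text{ and }b\in I)=u/(L\ell).
\end{equation}
Call a $k$-tuple of combs $(z_j,I_j)$, with measures $\nu_j$, \emph{good} if
$$
\Big|\int f\,d\lambda_1\cdots d\lambda_k-f_0(z_1,\ldots,z_k)\Big|\leq\e/4
$$
for all probability measures $\lambda_j\leq\nu_j/\alpha$.

\begin{claim}
A tuple of $k$ independent random combs is good with probability at least $1-\e/2$.
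\end{claim}
\begin{proof}[Proof of Claim]
Given $\lambda_j$, let $\psi_j=\alpha\,d\lambda_j/d\nu_j$, which is $[0,1]$-valued. Then $\lambda_j=\sum_{b\in I_j}\lambda_{j,b}$, where $\lambda_{j,b}$ has density $\psi_j/(\alpha|I_j|)$ with respect to the uniform measure on $z_j^b$. If $m_{j,b}$ is the average of $\psi_j$ on $z_j^b$, then $\sum_{b\in I_j}m_{j,b}=\alpha|I_j|$. For $\bb\in\prod_jI_j$, let $\lambda_{\bb}=\bigotimes_j\lambda_{j,b_j}$, which is supported on $Z_{\bb}=\prod_jz_j^{b_j}$. Since $f_0$ is constant on the union of these boxes, we must bound $\sum_{\bb}\int(f-f_0)\,d\lambda_{\bb}$. With $b=\max\bb$ and $g_b=f_{b+1}-f_b$, write
$$
f-f_0=(f-f^{\bb})+r_{\bb}+1_{\{\bb\text{ tied}\}}\,g_b.
$$
Thus $r_{\bb}=f_b-f_0$ if $\bb$ is tied, and $r_{\bb}=F_{j,b}-f_0$ if the maximum is attained only at $j$. We bound the three contributions by quantities which do not depend on the $\lambda_j$.

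The first contribution is at most
$$
T=\frac{1}{\alpha^k\prod_j|I_j|}\sum_{\bb}\frac{\|(f-f^{\bb})1_{Z_{\bb}}\|_\square}{\mu(Z_{\bb})},
$$
and $\EE T\leq2\xi\alpha^{-k}=O(\e^3)$ by \eqref{eq:chain}.

For the second, let $h_j$ be the pointwise maximum of $|f_b-f_0|$ and $|F_{j,b}-f_0|$ over $b\in[L]$. Doob's inequality gives $\|h_j\|_2^2\leq4\eta$. If $b_j=\max\bb$ and $x\in Z_{\bb}$, then $r_{\bb}(x)$ is unchanged when $x_j$ is replaced by $z_j$. So $|r_{\bb}(x)|\leq\sum_jh_j(x_{-j},z_j)$, where $x_{-j}$ denotes the other $k-1$ coordinates. By Cauchy--Schwarz, the second contribution is at most $\sum_jT_j$, where
$$
T_j^2=\alpha^{1-k}\int h_j(x_{-j},z_j)^2\prod_{l\neq j}d\nu_l(x_l).
$$
We have $\EE T_j^2\leq4\eta\alpha^{1-k}=O(c\e^3)$.

For the third, group the tied vectors by the first two indices $i<j$ at which the maximum is attained. Fix $i,j$, and put $u=|I_i|$ and $v=|I_j|$. Let $\lambda'$ and $\nu'$ be the products of the $\lambda_l$ and of the $\nu_l$ over $l\neq i,j$. The measures $\lambda_{\bb}$ in this group with maximum $b$ sum to $\lambda_{i,b}\otimes\lambda_{j,b}\otimes\lambda'_b$ for some $\lambda'_b\leq\lambda'$. Fix the other coordinates $y\in V^{k-2}$, and let $g_{b,y}$ be the resulting restriction of $g_b$ to $z_i^b\times z_j^b$. Summing over $b\in I_i\cap I_j$, we have
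$$
\sum_b\Big|\int g_{b,y}\,d\lambda_{i,b}\,d\lambda_{j,b}\Big|\leq\sum_b\frac{\kappa_{u,v}(g_{b,y})(m_{i,b}m_{j,b})^{1/4}}{(uv\alpha^2)^{3/4}}\leq\Big(\frac{1}{uv\alpha^2}\sum_b\kappa_{u,v}(g_{b,y})^2\Big)^{1/2},
$$
by Cauchy--Schwarz and the bound $\sum_b(m_{i,b}m_{j,b})^{1/2}\leq\alpha\sqrt{uv}$. Now integrate against $\lambda'\leq\alpha^{2-k}\nu'$ and apply Cauchy--Schwarz again. The group contributes at most $T_{ij}$, where
$$
T_{ij}^2=\frac{1}{uv\alpha^k}\sum_{b\in I_i\cap I_j}\int\kappa_{u,v}(g_{b,y})^2\,d\nu'(y).
$$
By \eqref{eq:comb} and Lemma \ref{lem:bessel},
$$
\EE T_{ij}^2=\frac{1}{\alpha^k(L\ell)^2}\sum_{b=1}^L\EE_{z_i,z_j,y}\sum_{u,v\leq L}\kappa_{u,v}(g_{b,y})^2=O\Big(\frac{\sum_b\|g_b\|_2^2}{\alpha^k(L\ell)^2}\Big)=O(c\e^3),
$$
since $\sum_{b=1}^L\|g_b\|_2^2\leq\eta$.

There are at most $k^2$ quantities $T,T_j,T_{ij}$. By Markov's inequality, the probability that one of them exceeds $\e/(4k^2)$ is $O(\e^2+c\e)$, which is at most $\e/2$ when $c$ is small.
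\end{proof}

It remains to turn the combs into parts. Let $m=\lceil M/\e^2\rceil$, and use Lemma \ref{lem:FK} to refine $\calP_L$ to a partition $\calP^*$ with $\|f-f_{\calP^*}\|_\square\leq\xi m^{-k}$. Take $\lfloor pm\rfloor$ copies of each comb, where $p$ is its probability. Since $\EE\nu=\mu$, we can assign disjoint sets $X$ to these copies so that $|X\cap Q|=\lfloor\nu(Q)|V|/m\rfloor$ for every $Q\in\calP^*$. Extend them to an equipartition with $m$ parts. This adds at most $|\calP^*|+1$ vertices to each set, and creates at most $M$ further parts.

Consider an $\e$-subbox of a box of parts arising from a good tuple. Deleting the added vertices changes its density by $o(1)$ as $|V|\to\infty$, and leaves a box $B$ with sides of size at least $\alpha|V|/m$. Let $\lambda_j$ give each $Q\in\calP^*$ the mass $|B_j\cap Q|/|B_j|$, spread uniformly on $Q$. Then $\lambda_j\leq\nu_j/\alpha$. Both $\lambda_j$ and the uniform measure on $B_j$ have density at most $m/\alpha$ with respect to $\mu$. Therefore $d_f(B)$ and $\int f\,d\lambda_1\cdots d\lambda_k$ are both within $\xi\alpha^{-k}$ of $d_{f_{\calP^*}}(B)$.

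So every $\e$-subbox has density within $\e/2$ of $f_0(z_1,\ldots,z_k)$, and the box of parts is $\e$-regular. The remaining boxes have total measure at most $\e/2+kM/m+o(1)<\e$.
\end{proof}

\section{A lower bound lemma}

Here we show that a regular partition must approximately determine any binary code which is written into the edges. This sharpens the conclusion drawn in \cite[Lemma 5.5]{ST}. The gain comes from adding up the irregularity produced by the different coordinates of the code. We write $\mathrm{dist}$ for Hamming distance.

\begin{lemma}\label{lem:sep}
Let $f$ be a $k$-graph on $V$, let $X\subseteq V$, and let $\chi:X\to\{0,1\}^m$. Suppose $Y_1,\ldots,Y_m\subseteq V^{k-1}$ are disjoint boxes whose sides have measure at least $\beta\geq2\e$, and that $f(x,y)=\chi_i(x)$ for all $x\in X$ and $y\in Y_i$. Then for every $\e$-regular partition $\calP$ there are vectors $\chi_P\in\{0,1\}^m$ such that
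$$
\sum_{P\in\calP}\sum_{x\in P\cap X}\mathrm{dist}(\chi(x),\chi_P)\leq2\e(2/\beta)^{k-1}|V|.
$$
\end{lemma}
\begin{proof}
Let $\chi_P$ be the coordinatewise majority of $\chi$ on $P\cap X$. Say $i$ \emph{divides} $P$ if $\chi_i$ takes each of its two values at least $\e|P|$ times on $P\cap X$. Let $\rho_i$ be the total measure of the parts divided by $i$. The double sum is at most $(\e m+\sum_i\rho_i)|V|$.

From each side $S$ of $Y_i$, delete the vertices whose part $Q$ satisfies $|Q\cap S|<\e|Q|$. This leaves a box $Y_i'$ of measure at least $(\beta/2)^{k-1}$. Suppose $i$ divides the part containing $x$, and $y\in Y_i'$. Then the box of $\calP^k$ containing $(x,y)$ has $\e$-subboxes of densities $0$ and $1$, so it is irregular. As the $Y_i'$ are disjoint, $(\beta/2)^{k-1}\sum_i\rho_i\leq\e$. Disjointness also gives $m\leq\beta^{1-k}$.
\end{proof}

We will apply the lemma in two forms.

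\begin{corollary}\label{cor:realize}
Suppose $\calH$ realizes $\calC\subseteq\{0,1\}^m$ and $4km\e\leq1$. Then there is a set of at most $M_{\calH}(\e)$ vectors in $\{0,1\}^m$ whose average distance from the elements of $\calC$ is at most $4\e(4km)^{k-1}$.
\end{corollary}
\begin{proof}
Take a large blowup in $\calH$ in which half of the vertices are shared equally among the $x_v$, and the other half are shared equally among the vertices of $e_1\cup\cdots\cup e_m$. Apply Lemma \ref{lem:sep} with $X$ the first half and $\beta=1/(2km)$.
\end{proof}

\begin{corollary}\label{cor:trim}
Fix $\kappa>0$, let $\e$ be sufficiently small, and suppose $\beta\geq\log^{-3}(1/\e)$ in Lemma \ref{lem:sep}. Then there are sets $X_P\subseteq P\cap X$, at most one for each $P\in\calP$, which cover all but $2\kappa|V|$ vertices of $X$, such that $|X_P|\geq\kappa|P|$ and $\chi$ is constant on $X_P$.
\end{corollary}
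\begin{proof}
The sets $\{x\in P\cap X:\chi(x)=\chi_P\}$ miss $o(|V|)$ vertices of $X$. Discard those of size less than $\kappa|P|$.
\end{proof}

To \emph{tag} a $k$-graph on $X$ by a map $\chi:X\to\{0,1\}^q$ is to add $|X|$ new vertices, in equal classes $W_{i,j}$ for $i\in[q]$ and $j\in[k-1]$, together with all edges $xw_1\ldots w_{k-1}$ such that $\chi_i(x)=1$ and $w_j\in W_{i,j}$ for all $j$. Corollary \ref{cor:trim} applies to the tagged $k$-graph when $q=O(\log^2(1/\e))$. We always choose the number of vertices so that the necessary divisibility conditions hold.

\section{Lower bounds in the tower range}

In this section we obtain both tower lower bounds from one random construction. Let $\theta$ be sufficiently small, let $q$ be the least even integer with $q\geq\log^2(1/\theta)$, and set
$$
n_1=2^q,\qquad n_{b+1}=2^{\sqrt{n_b}}.
$$
These numbers are powers of $4$, they satisfy $n_b\geq Tw(b)$, and $n_1$ is superpolynomial in $1/\theta$.

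Given $s$, let $\Omega$ be a set whose size is a sufficiently large multiple of $n_{s+1}$. Fix successively finer partitions $\calQ_1,\ldots,\calQ_{s+1}$ of $\Omega$, where $\calQ_b$ has $n_b$ equal parts. We call these parts the \emph{$b$-cells}, and write $x^b$ for the $b$-cell containing $x$. An \emph{admissible family} consists of at most $n_s$ disjoint nonempty subsets of $\Omega$, each inside a $1$-cell, which together cover at least half of $\Omega$.

\begin{proposition}\label{prop:core}
There is $c=c(k)>0$ for which the following hold.
\begin{enumerate}[(a)]
\item If $s=\lfloor c\theta^{-k-5/2}/\log(1/\theta)\rfloor$, there is a $k$-graph $G$ on $\Omega$ such that, for every admissible family $\calA$, the boxes $X\in\calA^k$ with $\osc_\theta(G;X)>\theta$ have total measure more than $\theta$.
\item If $k=2$ and $s=\lfloor c\theta^{-4}\rfloor$, there is a graph $G$ on $\Omega$ such that the same conclusion holds for the boxes $X\in\calA_1\times\calA_2$, for any two admissible families $\calA_1,\calA_2$.
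\end{enumerate}
\end{proposition}

\subsection{The construction}
Let $K$ be large in terms of $k$, and let $c$ be small in terms of $K$. Put
$$
\alpha=2\theta,\qquad\gamma=8\theta,\qquad\delta_0=8\alpha,\qquad\Delta=\{1,\tfrac12,\tfrac14,\ldots\}\cap[\alpha,1].
$$
Set $L=\lceil\theta^{-1/2}/\log(1/\theta)\rceil$ in case (a), and $L=1$ in case (b). A \emph{$(b,\delta)$-random subset} of a cell is the union of the $(b+1)$-cells in it which survive when each is kept independently with probability $\delta$.

We define a collection of \emph{terms} $\tau$, each with a random set $R_\tau\subseteq\Omega^k$ and a probability $p_\tau\leq1/2$. For each level $b\in[s]$ there are two types.
\begin{enumerate}[(I)]
\item There is a term for each tuple $(Z_1,\ldots,Z_k)$ of distinct $1$-cells. For each $b$-cell $Y\subseteq Z_k$ and each $j<k$, take a $(b,\delta_0)$-random subset $U_j^Y$ of $Z_j$. Set
$$
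R_\tau=\bigcup_YU_1^Y\times\cdots\times U_{k-1}^Y\times Y,\qquad p_\tau=K\theta/L.
$$
\item In case (a) only, there is a term for each $\delta,\delta'\in\Delta$ and each tuple $(Z_1,\ldots,Z_k)$ of cells lying in distinct $1$-cells, where $Z_1,\ldots,Z_{k-2}$ are $1$-cells and $Z_{k-1},Z_k$ are $b$-cells. Take $(b,\delta_j)$-random subsets $U_j\subseteq Z_j$, where $(\delta_1,\ldots,\delta_k)=(\delta_0,\ldots,\delta_0,\delta,\delta')$. Set
$$
R_\tau=U_1\times\cdots\times U_k,\qquad p_\tau=KL\theta^3/(\delta\delta').
$$
\end{enumerate}
Replace each $R_\tau$ by its closure under permutations of the coordinates. Let $a_\tau$ equal $1$ or $-1$ with probability $p_\tau/2$ each, and $0$ otherwise. All choices are independent. Writing $\phi(t)$ for the point of $[0,1]$ nearest to $t$, define the symmetric function
$$
f=\phi\Big(\frac12+\gamma\sum_\tau a_\tau1_{R_\tau}\Big).
$$
For each $x\in\Omega^k$ we have
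\begin{equation}\label{eq:var}
\gamma^2\sum_\tau p_\tau\PP(x\in R_\tau)\leq\frac1{128}.
\end{equation}
Indeed, type I contributes $O(Ks\theta^{k+2}/L)$ and type II contributes $O(KsL\theta^{k+3}|\Delta|^2)$, and both are $O(Kc)$.

Let $N$ be as in Lemma \ref{lem:sampling}. A \emph{sample} is a sequence in $\Omega^N$ whose entries lie in one $1$-cell. Set $\Phi(\xx_1,\ldots,\xx_k)=1$ if the samples $\xx_j$ lie in distinct $1$-cells and $\osc_\alpha(f[\xx];[N]^k)\geq\gamma/2$, and set $\Phi=0$ otherwise. We write $\EE\Phi$ for its expectation over the construction, with the samples held fixed.

\subsection{Choosing the partition first}
Call a probability distribution on samples \emph{balanced} if each of the $N$ entries has law at most $4\mu$. The following lemma shows that balanced distributions gain almost nothing by depending on $f$.

\begin{lemma}\label{lem:transfer}
There is an outcome of the construction such that, for all balanced $\pi_1,\ldots,\pi_k$,
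$$
\int\Phi\,d\pi_1\cdots d\pi_k\geq\int\EE\Phi\,d\pi_1\cdots d\pi_k-\theta.
$$
\end{lemma}
\begin{proof}
We organize the random choices into arrays. For each type and level, and each $\delta,\delta'$ in type II, there is one array of coefficients $a_\tau$, and one array of membership bits for each coordinate in which random subsets are taken. After adding unused entries, each array has independent, identically distributed entries indexed by a product $\calQ_{r_1}\times\cdots\times\calQ_{r_k}$. When $x_1,\ldots,x_k$ lie in distinct $1$-cells, $f(x)$ is a fixed function of the entries with indices $(x_{\sigma(1)}^{r_1},\ldots,x_{\sigma(k)}^{r_k})$, for permutations $\sigma$.

Call $r=\max_jr_j$ the \emph{rank} of the array. A coefficient array of rank $r$ has at least $n_r^2$ entries. A membership array of level $b$ has rank $b+1$ and at least $n_{b+1}n_b$ entries. Thus every array of rank $r$ has $A$ entries for some
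\begin{equation}\label{eq:size}
A\geq\sqrt{n_1}\,n_r\log n_r.
\end{equation}
List the $T=\theta^{-O(1)}$ arrays in order of nondecreasing rank, and let $\Phi_t$ be the conditional expectation of $\Phi$ given the first $t$. Then $\Phi_0=\EE\Phi$ and $\Phi_T=\Phi$. It suffices to show that, whatever the first $t-1$ arrays are, array $t$ can be chosen so that $|\int(\Phi_t-\Phi_{t-1})\,d\pi_1\cdots d\pi_k|\leq\theta/T$ for all balanced $\pi_j$.

Suppose array $t$ has rank $r$. The \emph{profile} of a sample records the $r$-cell of each entry and, for each pair of entries, the last level at which they share a cell. For samples in distinct $1$-cells, the profiles determine which entries of the first $t$ arrays are read by $\Phi$. They also determine which of the indices read in each later array coincide, and hence the joint law of those entries. So $\Phi_t$ and $\Phi_{t-1}$ depend only on the profiles.

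There are at most $n_r^N(s+1)^{N^2}$ profiles. Consider the polytope of probability distributions on profiles in which each entry lies in each $r$-cell with probability at most $4/n_r$. After adding slack variables, it is defined by $Nn_r+1$ equations in at most $n_r^{2N^2}$ nonnegative variables. A vertex is determined by its support, which has size at most $Nn_r+1$. Hence there are $2^{O(N^3n_r\log n_r)}$ vertices. By multilinearity, we need only treat $k$-tuples of vertices.

For a fixed such tuple, the integral is a function of array $t$ with mean zero. Changing one entry changes it by at most the probability that this entry is read, which is at most $k!(4N)^k/A$. By McDiarmid's inequality, its absolute value exceeds $\theta/T$ with probability at most $2\exp(-\theta^{O(1)}A)$. Since $n_1$ is superpolynomial in $1/\theta$, \eqref{eq:size} and a union bound complete the proof.
\end{proof}

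\subsection{Irregularity of fixed samples}
Fix samples $\xx_1,\ldots,\xx_k$ in distinct $1$-cells, and regard functions on $\Omega^k$ as functions on $[N]^k$ through them. A term $\tau$ is \emph{visible} if $1_{R_\tau}$ is identically $1$ on some $\alpha$-subbox of $[N]^k$ and identically $0$ on another. Set
$$
\Lambda=\sum_\tau p_\tau\PP(\tau\text{ is visible}).
$$
We first use symmetrization to show that the other terms are unlikely to cancel a visible one.

\begin{lemma}\label{lem:symm}
We have $\EE\Phi\geq\frac18\min\{1,\Lambda\}$.
\end{lemma}
\begin{proof}
Let $\calE_\tau$ be the event that $\tau$ is visible and $a_\tau\neq0$. These events are independent, so one of them occurs with probability at least $1-e^{-\Lambda}\geq\frac12\min\{1,\Lambda\}$. Order the terms, and condition on $\calE_\tau$ being the first to occur, and on $R_\tau$. Fix subboxes $B$ and $B'$ on which $1_{R_\tau}$ is $1$ and $0$, respectively. It suffices to show that $\Phi=1$ with conditional probability at least $1/4$.

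Let $g=\gamma\sum_{\tau'\neq\tau}a_{\tau'}1_{R_{\tau'}}$. Its summands remain independent and symmetric. Their second moments have at most doubled, since $\PP(\calE_{\tau'})\leq1/2$. By \eqref{eq:var} and Chebyshev's inequality, $\PP(|g(x)|>1/4)\leq1/4$ for each $x$. So with probability at least $1/2$, we have $|g|\leq1/4$ on at least half of $B$.

Suppose this happens, and let $f_\pm=\phi(\frac12+g\pm\gamma1_{R_\tau})$. The difference $f_+-f_-$ is nonnegative, equals $2\gamma$ on at least half of $B$, and vanishes on $B'$. Hence $\osc_\alpha(f_+-f_-)\geq\gamma$, and one of $f_+,f_-$ has oscillation at least $\gamma/2$. Finally, $a_\tau$ is a uniform sign independent of $g$.
\end{proof}

We now estimate $\Lambda$. Let $\nu$ be the empirical measure of a sample. A cell is \emph{heavy} if its $\nu$-measure is at least $\alpha$, and the sample is \emph{diffuse} if no $(s+1)$-cell is heavy. The \emph{depth} of a point $x$ in the $1$-cell of the sample is the largest $b$ for which $x^b$ is heavy. Let $m$ be the least integer with $\nu(\text{depth}\leq m)\geq1/2$. Let $D$ be the depth of a $\nu$-random point conditioned to have depth at least $m$. Then
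\begin{equation}\label{eq:depth}
D\geq m\qquad\text{and}\qquad\nu(\text{depth}=b)\geq\tfrac12\PP(D=b)\text{ for all }b.
\end{equation}
Say a set $U$ \emph{splits} $\nu$ if $\alpha\leq\nu(U)\leq1-\alpha$.

\begin{lemma}\label{lem:split}
Let $m\leq b\leq s$.
\begin{enumerate}[(i)]
\item A $(b,\delta_0)$-random subset of the $1$-cell of the sample splits $\nu$ with probability at least $1/2$.
\item Let $Z$ be a heavy $b$-cell, and let $w(Z)$ be the $\nu$-measure of its points of depth $b$. For some $\delta\in\Delta$, a $(b,\delta)$-random subset of $Z$ splits $\nu$ with probability at least $\delta w(Z)/(16\alpha)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The set $S$ of points of depth at most $b$ has $\nu(S)\geq1/2$, and is a union of $(b+1)$-cells which are not heavy. For the random set $U$, the variable $\nu(U\cap S)$ therefore has variance at most $\alpha$ times its mean. Suppose the mean lies in $[4\alpha,8\alpha]$. Then $\nu(U\cap S)<\alpha$ has probability at most $4/9$ by Chebyshev's inequality, and $\nu(U\cap S)>1/4$ has probability at most $32\alpha$ by Markov's inequality. So $U$ splits $\nu$ with probability at least $1/2$. This proves (i).

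In (ii) the mean is $\delta w(Z)$. If $w(Z)\geq4\alpha$, choose $\delta$ so that it lies in $[4\alpha,8\alpha]$. Otherwise take $\delta=1$. Then $U=Z$, which splits $\nu$ because $Z$ is heavy and $\nu(S\setminus Z)\geq1/2-4\alpha$.
\end{proof}

Let $\nu_j,m_j,D_j$ be associated with $\xx_j$, with the $D_j$ independent. Define the following functions of the samples:
$$
\sigma_1=\PP\Big(D_k\geq\max_{j<k}D_j+L-1\Big),\qquad\sigma_2=\PP\Big(D_{k-1}=D_k=\max_{j\leq k}D_j\Big).
$$

\begin{lemma}\label{lem:count}
Suppose the samples are diffuse and lie in distinct $1$-cells. Then $\Lambda\geq2^{-k-10}K\theta(\sigma_1+L\sigma_2)$ in case \textup{(a)}, and $\Lambda\geq K\theta/2$ in case \textup{(b)}.
\end{lemma}
\begin{proof}
Consider terms for which each $Z_j$ lies in the $1$-cell of $\xx_j$. If $\sigma_1>0$, there are at least $L$ levels $b\leq s$ such that $b\geq m_j$ for all $j<k$ and $\nu_k$ has a heavy $b$-cell $Y$. At such a level, the type I term is visible whenever $U_j^Y$ splits $\nu_j$ for all $j<k$. By Lemma \ref{lem:split}(i), type I contributes at least $2^{1-k}K\theta$ to $\Lambda$. In case (b) we have $\sigma_1>0$ for at least one ordering of the two samples, and the construction is symmetric, so that case is finished.

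A type II term is visible whenever each $U_j$ splits $\nu_j$. Let $\max_jm_j\leq b\leq s$, and let $Z_{k-1},Z_k$ be heavy $b$-cells for $\nu_{k-1},\nu_k$. With $\delta,\delta'$ supplied by Lemma \ref{lem:split}(ii), the corresponding term contributes at least
$$
\frac{KL\theta^3}{\delta\delta'}\cdot2^{2-k}\cdot\frac{\delta w(Z_{k-1})}{16\alpha}\cdot\frac{\delta'w(Z_k)}{16\alpha}=2^{-k-8}KL\theta\,w(Z_{k-1})w(Z_k).
$$
Summing over the cells and over $b$, and using \eqref{eq:depth}, gives at least $2^{-k-10}KL\theta\sigma_2$.
\end{proof}

\subsection{Completing the lower bounds}

\begin{proof}[Proof of Proposition \ref{prop:core}]
Fix the outcome $f$ from Lemma \ref{lem:transfer}. Given an admissible family, discard its sets of measure less than $1/(4n_s)$. The remaining sets cover at least a quarter of $\Omega$. Choose one of them with probability proportional to its size, and then choose $N$ independent uniform points in it. The resulting distribution on samples is balanced. In case (a), let all $\pi_j$ be this distribution. In case (b), let $\pi_j$ be the one coming from $\calA_j$.

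Two of the $k$ samples share a $1$-cell with probability at most $4k^2/n_1$. Two entries of one sample share an $(s+1)$-cell with probability at most $4n_s/n_{s+1}$. Hence Lemma \ref{lem:count} applies outside a set of measure at most $\theta^2$.

In case (a), once the samples are also random, $D_1,\ldots,D_k$ are independent copies of one variable $D$. Let $d$ be a median of $D$. If $\PP(D\geq d+L)\geq1/4$, then $\sigma_1$ has mean at least $2^{-k-1}$. Otherwise $\PP(d\leq D<d+L)\geq1/4$, and by Cauchy--Schwarz $\sigma_2$ has mean at least $2^{2-k}/(16L)$. So $\sigma_1+L\sigma_2$ has mean at least $2^{-k-2}$, of which the exceptional set accounts for at most $(L+1)\theta^2=o(1)$.

The lower bounds in Lemma \ref{lem:count} are less than $1$, since $L\theta=o(1)$. In both cases, Lemma \ref{lem:symm} now gives $\int\EE\Phi\,d\pi_1\cdots d\pi_k=\Omega(K\theta)$. We choose $K$ so that this is at least $(4^k+3)\theta$. By Lemma \ref{lem:transfer}, $\Phi=1$ with probability at least $(4^k+2)\theta$.

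On the other hand, if the chosen box $X$ has $\osc_\theta(f;X)\leq2\theta$, then Lemma \ref{lem:sampling} shows that $\Phi=1$ with conditional probability at most $\theta$. Thus $\osc_\theta(f;X)>2\theta$ with probability more than $4^k\theta$, and such boxes have total measure more than $\theta$.

Finally, form $G$ by taking each $k$-set independently with the probability given by $f$. By Hoeffding's inequality and a union bound over boxes, we can arrange that $\|G-f\|_\square=o(1)$ as $|\Omega|\to\infty$. On boxes whose sides have measure at least $1/(4n_s)$, replacing $f$ by $G$ therefore changes $\osc_\theta$ by $o(1)$.
\end{proof}

In the next two proofs, $\theta=C\e$ for a large constant $C=C(k)$. We identify the $1$-cells with $\{0,1\}^q$, and we use Corollary \ref{cor:trim} with $\chi(x)=x^1$ and $\kappa=1/(4(k+2))$. If $|V|\leq(k+2)|\Omega|$ and $|\calP|\leq n_s$, the sets $X_P$ form an admissible family. Moreover, a subset of $X_P$ of relative size at least $\theta$ has relative size at least $\e$ in $P$.

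\begin{proof}[Proof of Theorem \ref{thm:height}]
The upper bound is Theorem \ref{thm:towerUB}. For the lower bound, tag the $k$-graph $G$ from Proposition \ref{prop:core}(a) by $\chi$. Suppose the result has an $\e$-regular partition with at most $n_s$ parts. If $\osc_\theta(G;\prod_jX_{P_j})>\theta$, then $\prod_jP_j$ is not $\e$-regular. So the irregular boxes have measure more than $2^{-k}\theta\geq\e$, a contradiction. Since $\Omega$ can be arbitrarily large, $M_{\calG^{(k)}}(\e)>n_s\geq Tw(s)$.
\end{proof}

\begin{theorem}\label{thm:towerLB}
Let $k\geq3$. If $\calH$ satisfies the conclusion of Fact \ref{fact:ST}\textup{(ii)}, then $M_{\calH}(\e)\geq Tw(\Omega(\e^{-4}))$. Some such property has $M_{\calH}(\e)\leq Tw(O(\e^{-4}))$.
\end{theorem}
\begin{proof}
Take $\Omega$ and $G$ from Proposition \ref{prop:core}(b). Build a graph $G'$ with sides $\Omega_1\sqcup W_1$ and $\Omega_2\sqcup W_2$, where $\Omega_1,\Omega_2$ are copies of $\Omega$, and each $W_j$ has size $|\Omega|$ and is divided into $q$ equal classes. Join $\Omega_1$ to $\Omega_2$ according to $G$. Join $x\in\Omega_j$ to the $i$th class of $W_{3-j}$ when $\chi_i(x)=1$. Make each side complete or empty, as needed to ensure that there is some $H\in\calH\cap(|\Omega|\otimes_kG')$.

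Suppose $\calP$ is an $\e$-regular partition of $H$ with at most $n_s$ parts. Apply Corollary \ref{cor:trim} to each $\Omega_j$, taking $Y_i$ to be the product of the $i$th class of $W_{3-j}$ with $C_1\times\cdots\times C_{k-2}$. This gives admissible families $\calA_1,\calA_2$.

Take a box in $\calA_1\times\calA_2$ with $\osc_\theta>\theta$, whose sides lie in the parts $P_1,P_2$. If $Q_j\in\calP$ satisfy $|Q_j\cap C_j|\geq\e|Q_j|$, then $P_1\times P_2\times Q_1\times\cdots\times Q_{k-2}$ is irregular. Such parts $Q_j$ cover at least half of $C_j$. The irregular boxes therefore have measure more than $2^{2-k}(k+2)^{-k}\theta\geq\e$, a contradiction.

For the second assertion, let $\calH$ consist of the $k$-partite $k$-graphs, with possibly empty classes $V_1,\ldots,V_k$, whose edges are the transversals containing an edge of some fixed bipartite graph between $V_1$ and $V_2$. This class is hereditary and meets $n\otimes_kG$ for every bipartite $G$. Partition $V_1$ and $V_2$ by Proposition \ref{prop:bip} with parameter $\e/k!$, and keep the other classes whole. A box of parts which is not transversal has no edges, and a transversal one is regular whenever its pair of sides in $V_1,V_2$ is. So the partition is $\e$-regular.
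\end{proof}

\section{The exponential range}

This section treats both ends of the exponential range. From now on, $k\geq3$.

\subsection{The lower bound}

\begin{theorem}\label{thm:expLB}
If $\calH$ realizes $\{0,1\}^m$ for every $m$, then $M_{\calH}(\e)\geq2^{\Omega(\e^{-1/(k-2)})}$. Some such property has $M_{\calH}(\e)\leq2^{O(\e^{-1/(k-2)})}$.
\end{theorem}
\begin{proof}
Let $m=\lfloor c\e^{-1/(k-2)}\rfloor$, with $c$ so small that $4km\e\leq1$ and $4\e(4km)^{k-1}\leq m/8$. By Corollary \ref{cor:realize}, at least half of $\{0,1\}^m$ is covered by $M_{\calH}(\e)$ Hamming balls of radius $m/4$. Each ball has measure at most $e^{-m/8}$, so $M_{\calH}(\e)\geq e^{m/8}/2$.

For the second assertion, let $\calH^*$ consist of the following $k$-graphs. The vertex set is $V=X\sqcup W_1\sqcup\cdots\sqcup W_r$, each $x\in X$ has a set $S(x)\subseteq[r]$, and the edges are the sets $\{x\}\cup e$ with $i\in S(x)$ and $e\in\binom{W_i}{k-1}$. This class is hereditary and realizes every $\{0,1\}^m$.

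Given $m$, make each $W_i$ of size at least $|V|/m$ a part. Merge the other $W_i$ greedily into at most $m+1$ parts of size at most $2|V|/m$. Partition $X$ according to which of the large $W_i$ have $i\in S(x)$. This uses at most $2^m+2m+1$ parts.

A box of parts containing an edge has one side in $X$, and its other $k-1$ sides are equal. If they are equal to a large $W_i$, then all its $\e$-subboxes have density $1-o(1)$ as $|V|\to\infty$, so it is regular. The other boxes containing edges have total measure at most $k(2/m)^{k-2}$. This is at most $\e$ for some $m=O(\e^{-1/(k-2)})$.
\end{proof}

\subsection{The upper bound}
We now remove the dependence on the dimension from the exponent in \cite{GSW}. The idea of classifying objects by their patterns on a random grid appears in the high-arity packing lemma of Coregliano and Malliaris \cite{CM}. To make the grid small, we use the relative deviation inequality of Vapnik and Chervonenkis, in the form proved in \cite{AS}. It states that if a set system has at most $\Pi$ traces on any $2n$ points, and $\mu_S$ is the empirical measure of $n$ independent points with law $\mu$, then
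\begin{equation}\label{eq:VC}
\PP\Big(\mu(A)-\mu_S(A)>t\sqrt{\mu(A)}\text{ for some $A$ in the system}\Big)\leq4\Pi e^{-nt^2/4}.
\end{equation}

\begin{theorem}\label{thm:expUB}
Let $f$ be a $k$-graph with $\SVC(f)\leq d$, and let $0<\rho<1/2$. There is a partition $\calP$ with
$$
\|f-f_{\calP}\|_1\leq\rho\qquad\text{and}\qquad\log|\calP|=O_{k,d}\big(\rho^{-(k-2)}\log^{k-1}(1/\rho)\big).
$$
If $\rho=\e^{k+2}$, then $\calP$ is $\e$-regular.
\end{theorem}
\begin{proof}
Here implied constants may depend on $d$. Fix $z\in V^{k-2}$. By the Sauer--Shelah lemma, the sets $\{x:f(z,x,y)=1\}$, for $y\in V$, have at most $(n+1)^d$ traces on any $n$ points. Let $e(z,S)\geq0$ be the maximum of $\mu(A)-2\mu_S(A)$ over all symmetric differences $A$ of two such sets. Outside the event in \eqref{eq:VC} we have $e(z,S)\leq t^2$. Taking $t^2$ to be a large multiple of $(\log n)/n$ gives $\EE_Se(z,S)=O((\log n)/n)$.

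Choose independent random $n$-term sequences $S_1,\ldots,S_{k-1}$ in $V$. For $0\leq j\leq k-1$, let $d_j(y,y')$ be the probability that $f(x,y)\neq f(x,y')$ when $x$ is drawn uniformly from $S_1\times\cdots\times S_j\times V^{k-1-j}$. By the symmetry of $f$,
$$
d_{j-1}(y,y')\leq2d_j(y,y')+e_j\qquad\text{for all }y,y',
$$
where $e_j$ is the average of $e(z,S_j)$ over $z\in S_1\times\cdots\times S_{j-1}\times V^{k-1-j}$. Fix the sequences so that $\sum_je_j=O((\log n)/n)$.

Let $\calP$ classify the vertices $y$ by the restriction of $f(\cdot,y)$ to $S_1\times\cdots\times S_{k-1}$. This grid is a union of $n^{k-2}$ lines, so $|\calP|\leq(n+1)^{dn^{k-2}}$. Vertices in the same part have $d_{k-1}=0$, and hence $d_0=O((\log n)/n)$. This is at most $\rho/k$ for some $n=O(\rho^{-1}\log(1/\rho))$. Then $\|f-E^j_{\calP}f\|_1\leq\rho/k$ for $j=k$, and by symmetry for every $j$. The operators $E^j_{\calP}$ are contractions in $L^1$, so $\|f-f_{\calP}\|_1\leq\rho$.

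On a box of $\calP^k$ with density $p$, the average of $|f-f_{\calP}|$ is $2p(1-p)\geq\min\{p,1-p\}$. If $\rho=\e^{k+2}$, then outside a set of boxes of measure at most $\e$ we have $\min\{p,1-p\}\leq\e^{k+1}$. Every such box is $\e$-regular.
\end{proof}

\subsection{A property with a large exponent}
Our last construction shows that the upper exponent must be quadratic in $k$. Recall $\lambda_k$ from Theorem \ref{thm:main}.

\begin{theorem}\label{thm:expEx}
The hereditary property $\calH$ of all $k$-graphs with $\SVC\leq1$ satisfies $M_{\calH}(\e)\geq2^{\Omega(\e^{-\lambda_k})}$.
\end{theorem}
\begin{proof}
Let $\kappa>0$ be small in terms of $k$, and set
$$
m=\lfloor\kappa/\e\rfloor,\quad t=\lfloor\kappa^4\e^{-1-1/k}\rfloor,\quad T=m^{k-2}t^{\binom k2},\quad h=\lfloor\kappa^2T/t\rfloor,\quad p=h/T.
$$
Then $h=\Theta(\e^{-\lambda_k})$ and $p=(1+o(1))\kappa^{-2}\e^{1+1/k}$. We read indices modulo $k$.

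A \emph{$j$-label} consists of an element $u_j\in\mathbb Z_m$ and elements $w_{i,j}\in[t]$ for $i\neq j$. A \emph{point} $\omega$ consists of a $j$-label for each $j$, subject to $\sum_ju_j=0$. Its \emph{$i$th view} $\omega_i$ records $u_j$ for $j\notin\{i,i+1\}$, and records $w_{j+1,j},w_{j+2,j},\ldots,w_{i,j}$ for each $j\neq i$. The set $\Gamma_i$ of $i$th views has size $T$. A \emph{line} in $\Gamma_i$ is obtained by varying one of the coordinates $w_{i,j}$, $j\neq i$, and fixing all other coordinates.

Let $V_i$ contain the same large number of copies of each pair consisting of an $i$-label and a sequence $A$ of $h$ distinct elements of $\Gamma_i$, no two on a line. Such a vertex \emph{accepts} $\omega$ if its label is the $i$-label of $\omega$ and $\omega_i\in A$. A transversal of $V_1,\ldots,V_k$ is an edge if its vertices accept a common point. Tag this $k$-graph by a code of length $O(\log(1/\e))$ which records the class and label of each vertex, and call the result $H$.

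We first check that $H\in\calH$. Take one vertex from each $V_i$ with $i\neq j$. These vertices accept at most one common point. Indeed, their labels determine everything except $w_{j+1,j},\ldots,w_{j-1,j}$, and the condition on lines determines these coordinates in turn. It follows that every slice of the untagged $k$-graph is a vertex-disjoint union of complete bipartite graphs and isolated vertices. Tagging preserves this structure, so $\SVC(H)\leq1$.

Suppose $\calP$ is an $\e$-regular partition of $H$ with $|\calP|<\frac\kappa2e^{\kappa h/8}$. Apply Corollary \ref{cor:trim}, and discard the sets $X_P$ of size less than $\kappa|V(H)|/|\calP|$. The remaining sets cover all but an $O(\kappa)$ fraction of each $V_i$. Each of them consists of vertices with a single label, and contains more than a $2e^{-\kappa h/8}$ fraction of the vertices with that label.

Fix a remaining set $X\subseteq V_i$, and call a view \emph{typical} for $X$ if the proportion of vertices of $X$ whose sequence contains it lies in $[p/8,1/2]$. At most $2pT$ views have proportion above $1/2$. Let $\Gamma'$ be the set of views with proportion below $p/8$, and suppose $|\Gamma'|\geq\kappa T$. At least half of the vertices of $X$ have $|A\cap\Gamma'|\leq p|\Gamma'|/4$. For $h$ independent uniform views, the probability that at most $p|\Gamma'|/4$ fall in $\Gamma'$ is at most $e^{-\kappa h/4}$ by Chernoff's bound. The probability that no two lie on a line is at least $(1-k\kappa^2)^h\geq e^{-\kappa h/8}$. So $X$ contains at most a $2e^{-\kappa h/8}$ fraction of the vertices with its label, a contradiction. Thus all but an $O(\kappa)$ fraction of the views are typical for $X$.

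Now choose a uniform point $\omega$, and uniform vertices $x_i\in V_i$ carrying its labels. For each $i$, the pair $(x_i,\omega_i)$ is uniform in $V_i\times\Gamma_i$. So with probability at least $1/2$, each $x_i$ lies in a remaining set $X_i$ for which $\omega_i$ is typical.

In that case the edges in $\prod_iX_i$ form a box whose sides have relative sizes in $[p/8,1/2]$. Putting $\theta=\e/\kappa$, we find one $\theta$-subbox of density $0$, and another of density at least $(p/(16\theta))^k>2\e$. Hence the box of $\calP^k$ containing $(x_1,\ldots,x_k)$ is irregular. The irregular boxes therefore have measure at least $(2k)^{-k}/(2m)>\e$, a contradiction.
\end{proof}

\section{The polynomial range}

In this section we locate the bottom of the polynomial range, and then assemble the proof of the main theorem.

\begin{theorem}\label{thm:poly}
Suppose that for every $m$, $\calH$ realizes an $m$-element subset of $\{0,1\}^m$. Then $M_{\calH}(\e)=\Omega(\e^{-1/(k-1)})$. Some such property has $M_{\calH}(\e)=O(\e^{-1/(k-1)})$. Moreover, for every $d\geq1$, there is a property of polynomial growth with $M_{\calH}(\e)=\Omega_d(\e^{-d/(k-1)})$.
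\end{theorem}
\begin{proof}
Let $m=\lfloor c\e^{-1/(k-1)}\rfloor$, with $c$ so small that $4\e(4km)^{k-1}\leq1/2$. If $\calH$ realizes $\calC\subseteq\{0,1\}^m$, then at least half of $\calC$ belongs to the set of vectors in Corollary \ref{cor:realize}. Thus
\begin{equation}\label{eq:poly}
M_{\calH}(\e)\geq|\calC|/2,
\end{equation}
which proves the first assertion.

The class of disjoint unions of cliques realizes the set of standard basis vectors in $\{0,1\}^m$, for every $m$. Given $m$ and a large member of this class, make each clique of size at least $|V|/m$ a part, and merge the others into at most $m+1$ parts of size at most $2|V|/m$. Only boxes $P^k$ with $P$ a merged part can be irregular, and these have total measure at most $(2/m)^{k-1}$. So $O(\e^{-1/(k-1)})$ parts suffice.

Finally, consider the subproperty of the class $\calH^*$ from the proof of Theorem \ref{thm:expLB} in which $|S(x)|\leq d$ for all $x$. The partition constructed there now has $O_d(m^d)$ parts, so the growth is at most polynomial. This subproperty realizes the set of all vectors of weight $d$, so \eqref{eq:poly} gives the last assertion.
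\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:ST}, $\calH$ lies in one of the four ranges, and that theorem supplies (4) and the upper bound in (3). In range (1), apply Fact \ref{fact:ST}(ii), Theorem \ref{thm:towerLB}, and Theorem \ref{thm:towerUB}. In range (2), the lower bound follows from Fact \ref{fact:ST}(iii) and Theorem \ref{thm:expLB}. The upper bound follows from Fact \ref{fact:ST}(i),(iii) and Theorem \ref{thm:expUB}, since $(k+2)(k-2)=k^2-4$. In range (3), the lower bound follows from Fact \ref{fact:ST}(iv) and Theorem \ref{thm:poly}.

The examples in Theorems \ref{thm:towerLB}, \ref{thm:expLB}, and \ref{thm:poly} attain the three lower bounds, and $\calG^{(k)}$ attains the upper bound in (1) by Theorem \ref{thm:height}. Theorem \ref{thm:poly} also shows that the exponents in range (3) are unbounded. The property in Theorem \ref{thm:expEx} lies in range (2) by that theorem and Theorem \ref{thm:expUB}, which gives the assertion about $\lambda_k$.
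\end{proof}

\section{Appendix}

We give the proof of the sampling lemma stated in Section \ref{sec:prelim}.

\begin{proof}[Proof of Lemma \ref{lem:sampling}]
Put $\xi=\theta^{k+2}$ and $r=\lceil\xi^{-2}\log N\rceil$, and fix a linear order on each $X_j$. Given $r$ tuples $y_1,\ldots,y_r$ of sample points from the coordinates other than $j$, reorder $X_j$ by decreasing value of $\frac1r\sum_tf(x,y_t)$, where $x$ occupies the $j$th coordinate. Break ties by the fixed order. Call an initial segment of such an order \emph{simple} if it ends at a point of $\xx_j$.

A box $U$ with simple sides is specified by at most $k^2r$ indices in $[N]$. Fix these indices and condition on the corresponding sample points. The other points remain independent, and $k^2r/N=o(\xi)$. By McDiarmid's inequality, with probability $1-O(e^{-\Omega(\xi^2N)})$, the empirical values of $\int f1_U$ and of the measures of the sides are all within $\xi$ of their true values. Since $r\log N=o(\xi^2N)$, this holds for all such $U$ simultaneously with probability at least $1-\theta/2$. With probability at least $1-\theta/2$, no $\xx_j$ has a repeated entry. Assume both events occur.

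Let $I_1\times\cdots\times I_k$ be a $2\theta$-subbox of $[N]^k$. By Hoeffding's inequality and a union bound, there are tuples $y_1,\ldots,y_r$ indexed by elements of $I_2\times\cdots\times I_k$ such that, at every point $x$ of $\xx_1$, the value $\frac1r\sum_tf(x,y_t)$ is within $\xi$ of the average of $f(x,\cdot)$ over $I_2\times\cdots\times I_k$. Replace $I_1$ by the indices of the first $|I_1|$ sample points in the associated order. This lowers the density by at most $2\xi$. Repeat for each of the other coordinates.

We arrive at the trace on the sample of a box $U$ with simple sides. Its sides have measure at least $2\theta-\xi\geq\theta$, and the density of the trace is within $O(\xi\theta^{-k})=O(\theta^2)$ of $d_f(U)$. So the largest density of a $2\theta$-subbox of the sample exceeds the largest density of a $\theta$-subbox of $X$ by at most $O(\theta^2)$. Applying the same argument to $1-f$, with the constants in the probability bounds halved, finishes the proof.
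\end{proof}

\end{document}
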